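# Coarse superrigidity for symmetric spaces and buildings

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X$ be the symmetric space of a split real group $KAN$ without rank one factors. We show that $X$ coarsely embeds in a symmetric space $Y$, of any rank, if and only if the Lie algebra of $AN$ embeds in that of $\mathrm{Isom}(Y)$. For every simple group of higher rank in characteristic zero, a coarse embedding into a product of simple groups over local fields forces one factor to have a compatible field and at least the same rank. In equal rank we extend the Fisher–Whyte rigidity theorem for symmetric spaces to coarse embeddings. We also show that these simple groups embed neither quasi-isometrically in finite products of hyperbolic spaces nor coarsely in mapping class groups.

## 1. Introduction

Symmetric spaces are always of noncompact type. A *coarse embedding* is a coarsely Lipschitz map $f$ such that $d(fx,fx')\to\infty$ uniformly as $d(x,x')\to\infty$.

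### Previous results

Quasi-isometries of irreducible higher rank symmetric spaces are rigid, by Kleiner–Leeb [KL] and Eskin–Farb [EF]. Fisher and Whyte [FW] treated quasi-isometric embeddings $X\to Y$ between irreducible spaces of equal rank at least 2. They proved that these are at bounded distance from totally geodesic embeddings under the following condition.

**(W)** Every linear isomorphism from a Cartan subspace of $X$ to one of $Y$ that takes root hyperplanes to root hyperplanes is a similarity.

Condition (W) holds, for instance, when $X$ and $Y$ have the same Weyl group [FW, §4]. Fisher and Whyte also built exotic embeddings, called *$AN$-maps*, from embeddings of Iwasawa subgroups. Nguyen [Ng] studied reducible spaces of equal rank.

For coarse embeddings, Bensaid [Be] proved that $\operatorname{rank}X\le\operatorname{rank}Y$. To my knowledge, rank and dimension were the only known obstructions to coarse embeddings between higher rank symmetric spaces. In the other direction, every hyperbolic group embeds quasi-isometrically in every symmetric space or Bruhat–Tits building of large enough rank [BDS, BN].

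Fisher and Whyte end their paper with the following questions.

- Does the existence of a quasi-isometric embedding force that of an $AN$-map?
- When do embeddings exist if the rank increases? Does an embedding in $Y\times\mathbb R^d$ give one in $Y$? Are embeddings $X\to X\times\mathbb R$ graphs of Lipschitz functions?
- What can be said of coarse embeddings, "perhaps a more natural geometric analogue of Margulis' superrigidity"?

### New results

Write $\mathcal N(E)$ for the number of unit balls needed to cover $E$. Call a coarsely Lipschitz map $f$ **thin** if for every $\varepsilon>0$ there is $C_\varepsilon$ with
$$\mathcal N\big(B(x,R)\cap f^{-1}B(y,1)\big)\le C_\varepsilon e^{\varepsilon R}\quad\text{for all }x,y,R.$$
Coarse embeddings are thin. So is the first component of a coarse embedding into $Y\times\mathbb R^d$.

**Theorem A.** *Let $X,Y$ be symmetric spaces whose isometry groups have Lie algebras $\mathfrak g=\mathfrak k\oplus\mathfrak a\oplus\mathfrak n$ and $\mathfrak h$. Suppose that $X$ has no rank one factor and that one of the following holds:*

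- *(a) $\mathfrak g$ is split;*
- *(b) $\mathfrak g$ and $\mathfrak h$ are complex;*
- *(c) $X$ is irreducible, $\operatorname{rank}X=\operatorname{rank}Y$, and the pair of root systems is not $(A_2,BC_2)$.*

*Then the following are equivalent.*

1. *There is a thin map $X\to Y$.*
2. *$X$ coarsely embeds in $Y\times\mathbb R^d$ for some $d\ge0$.*
3. *$X$ quasi-isometrically embeds in $Y$.*
4. *$\mathfrak a\oplus\mathfrak n$ is isomorphic to a subalgebra of $\mathfrak h$.*

In (a) and (b) the rank of $Y$ is arbitrary. For example, for $n\ge2$ the Siegel space $Sp_{2n}(\mathbb R)/U(n)$ coarsely embeds in $SL_m(\mathbb R)/SO(m)$ exactly when $m\ge2n$. Indeed, $\mathfrak n$ has nilpotency class $2n-1$, and (4) with Lie's theorem bounds this class by $m-1$.

Below, groups carry word metrics from compact generating sets. They are thus quasi-isometric to their symmetric spaces or buildings, and to their cocompact lattices. A *simple group* means the group of rational points of an almost simple algebraic group over a local field.

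**Theorem B.** *Let $k=\mathbb R$ or $\mathbb Q_p$, and let $G$ be a simple group of rank $r\ge2$ over a finite extension of $k$. Let $H_1,\dots,H_m$ be simple groups over arbitrary local fields $\ell_1,\dots,\ell_m$. If there is a thin map $G\to H_1\times\dots\times H_m$, then for some $i$ the field $\ell_i$ is a finite extension of $k$ and $\operatorname{rank}H_i\ge r$.*

So $SL_3(\mathbb Q_p)$ coarsely embeds in no symmetric space and in no $SL_n(\mathbb Q_{p'})$ with $p'\ne p$. Likewise $SL_3(\mathbb R)$ coarsely embeds in no $SL_n(\mathbb Q_p)$. For these sources, the sum of ranks in Bensaid's inequality is replaced by their maximum.

**Theorem C.** *Let $X,Y$ be symmetric spaces of the same rank $r\ge2$ satisfying (W), with $X$ irreducible. Every thin map $X\to Y$, and in particular every coarse embedding, is at bounded distance from a totally geodesic homothetic embedding.*

The case $Y=X$ shows that every coarse embedding $X\to X\times\mathbb R^d$ is the graph of a Lipschitz function, up to an isometry of $X$ and bounded error. It also shows that every injective Lipschitz self-map of a cocompact lattice in $\mathrm{Isom}(X)$ is a quasi-isometry.

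**Theorem D.** *Let $G$ be as in Theorem B. Let $M$ be a metric space with $\mathcal N(B(y,R))\le Ce^{CR}$ for all $y,R$, which embeds quasi-isometrically in a finite product of Gromov hyperbolic spaces. Then there is no thin map $G\to M$. In particular:*

- *$G$ does not embed quasi-isometrically in any finite product of trees or Gromov hyperbolic spaces;*
- *$G$ does not coarsely embed in the mapping class group of any compact surface.*

The first consequence is the case $M=G$. The second uses [BBF, Hu], and is a coarse version, for cocompact lattices, of the Farb–Kaimanovich–Masur theorem [FM]. The growth hypothesis is needed, since $G$ coarsely embeds in a finite product of trees of unbounded valence [Dr]. Earlier, Haettel [Ha] showed that $G$ is not coarse median. Obstructions to embedding right-angled Artin groups in products are given in [BBP].

### Scope and method

For non-split $X$ outside cases (b) and (c), I obtain (4) only up to the brackets inside each simple root group (Theorem 4.1). When (W) fails, I do not show that a *given* coarse embedding in equal rank is quasi-isometric.

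Following Shalom [Sh], we use amenability to replace the map by a stationary random map on $AN$. As in Margulis's proof of superrigidity [Ma], the multiplicative ergodic theorem then attaches linear data to flats. The central step is Lemma 3.1: in higher rank, these data vary by a homomorphism along every non-simple root group. A volume count shows that this homomorphism is nontrivial.

## 2. Conventions

The positive constants $c,C$ may change from line to line. All our targets have at most exponential growth, so a thin map satisfies
$$\mathcal N\big(B(x,R)\cap f^{-1}B(y,t)\big)\le C_\varepsilon e^{\varepsilon R+Ct}.\tag{2.1}$$
Thinness is preserved by composition with quasi-isometries. After a bounded change we may take $f$ to be Borel.

Let $k=\mathbb R$ or $\mathbb Q_p$. Let $G$ be the group of $k$-points of a semisimple $k$-group all of whose $k$-simple factors have rank at least 2. By restriction of scalars this covers all the sources above.

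Let $\Lambda$ be the cocharacter lattice of a maximal split torus $\mathbf T$, and put $\mathfrak a=\Lambda\otimes\mathbb R$. Set $\varpi=e$ if $k=\mathbb R$ and $\varpi=1/p$ otherwise, and let $q=|\varpi|>1$. For $v\in\Lambda$, the element $a_v=v(\varpi)$ acts on the root space $\mathfrak g_\gamma$ by $\varpi^{\gamma(v)}$. When $k=\mathbb R$, we identify $\mathfrak a$ with a Cartan subspace, so that $a_v=e^v$.

Let $\Psi$ be the set of indivisible positive roots, and put $U_\alpha=\exp(\mathfrak g_\alpha\oplus\mathfrak g_{2\alpha})$ for $\alpha\in\Psi$. Let $\mathfrak n$ be the sum of the positive root spaces and $N=\exp\mathfrak n$. The group $S=N\rtimes\{a_v:v\in\Lambda\}$ is closed, cocompact and amenable.

Let $\mathfrak n^+$ be the ideal spanned by the $\mathfrak g_\gamma$ with $\gamma>0$ not a multiple of a simple root, and let $N^+=\exp\mathfrak n^+$. We use four standard facts.

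- **(F1)** The simple root spaces generate $\mathfrak n$, and the $U_\alpha$ with $\alpha$ simple generate $N$.
- **(F2)** The centre $\mathfrak z$ of $\mathfrak n$ is the sum of the highest root spaces $\mathfrak g_\delta$ of the simple factors. By the rank hypothesis, $\mathfrak z\subset\mathfrak n^+$.
- **(F3)** If $0\ne y\in\mathfrak g_\gamma$ and $\langle\beta,\gamma^\vee\rangle=-j<0$, then $(\operatorname{ad}y)^j$ is injective on $\mathfrak g_\beta$.
- **(F4)** If $k=\mathbb R$ and $v_0\in\mathfrak a$ is regular, then $n\mapsto\mathrm{Ad}(n)v_0$ is a polynomial bijection $N\to v_0+\mathfrak n$ with polynomial inverse. Hence $d(o,no)\le C\log(2+\|\mathrm{Ad}(n)v_0\|)$, where $o\in X$ is the base point.

## 3. Coherent families of gradings

Let $V$ be a finite-dimensional vector space over any local field. A *grading* is a decomposition $V=\bigoplus_{\chi\in\mathfrak a^*}V_\chi$. For $x\ne0$ and $v\in\mathfrak a$, put
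$$\operatorname{ord}(x,v)=\min\{\chi(v):x_\chi\ne0\}.$$

Consider a measurable family of gradings $V_\chi(n)$, indexed by a conull set $N_0\subset N$, with weights in a fixed finite set. Call it **coherent** if
$$\operatorname{ord}_n(\cdot,v)=\operatorname{ord}_{nm}(\cdot,v)$$
whenever $n,nm\in N_0$, $v\in\Lambda$, and $\{a_{-tv}ma_{tv}:t\in\mathbb N\}$ is bounded. The last condition says that the rays $na_{tv}$ and $nma_{tv}$ stay a bounded distance apart.

Let $\mathcal C$ be the closed cone spanned by the positive roots, and let $\mathcal C^+=\mathcal C\setminus\{0\}$. Coherence for all dominant $v$ shows that the spaces
$$E_\chi=\bigoplus_{\chi'\in\chi+\mathcal C}V_{\chi'}(n),\qquad E_\chi^+=\bigoplus_{\chi'\in\chi+\mathcal C^+}V_{\chi'}(n)$$
do not depend on $n$. For $u\in U_\alpha$, coherence for all $v$ with $\alpha(v)\ge0$ gives
$$V_\chi(nu)\subset\bigoplus_{t\ge0}V_{\chi+t\alpha}(n).\tag{3.1}$$

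Fix one member $(V_\chi)$ of the family as a reference, and use it to grade $\operatorname{End}V$. Each convex cone $\mathcal D\subset\mathcal C^+$ gives a unipotent group
$$\mathcal U(\mathcal D)=1+\bigoplus_{\chi\in\mathcal D}(\operatorname{End}V)_\chi .$$
Write $\mathcal U_\alpha=\mathcal U(\mathbb R_{>0}\alpha)$.

There is a unique $\psi(n)\in\mathcal U(\mathcal C^+)$ carrying each $V_\chi$ onto $V_\chi(n)$, namely the map inducing the identity on each $E_\chi/E_\chi^+$. Put $\theta(n,m)=\psi(n)^{-1}\psi(nm)$. Then
$$\theta(n,mm')=\theta(n,m)\,\theta(nm,m'),$$
and (3.1) says that $\theta(n,u)\in\mathcal U_\alpha$ for $u\in U_\alpha$.

If $V$ is a Lie algebra and the gradings respect the bracket, then $\psi(n)$ is an automorphism. Indeed, for $x\in V_\chi$ and $y\in V_{\chi'}$, the element $[\psi(n)x,\psi(n)y]$ lies in $V_{\chi+\chi'}(n)$ and equals $[x,y]$ modulo $E^+_{\chi+\chi'}$.

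**Lemma 3.1.** *There is a continuous homomorphism $\rho:N^+\to\mathcal U(\mathcal C^+)$ with the following properties. Given $w\in N^+$, $m\in N$, and $u\in U_\alpha$, $u'\in U_\beta$ for distinct simple roots $\alpha,\beta$, almost every $n$ satisfies*

- *(i) $\theta(n,w)=\rho(w)$;*
- *(ii) $\theta(n,m)^{-1}\rho(w)\,\theta(n,m)=\rho(m^{-1}wm)$;*
- *(iii) $\theta(n,u)\,\theta(n,u')=\theta(n,u')\,\theta(n,u)\,\rho(u^{-1}u'^{-1}uu')$.*

*Moreover, for $z\in\exp\mathfrak z$, the element $\sigma(z)=\psi(n)\rho(z)\psi(n)^{-1}$ is almost everywhere independent of $n$, and $V_\chi(zn)=\sigma(z)V_\chi(n)$ for almost every $n$.*

*Proof.* Let $\alpha\ne\beta$ be any two elements of $\Psi$, and take $u\in U_\alpha$ and $u'\in U_\beta$. Put $\mathcal D=\mathbb R_{\ge0}\alpha+\mathbb R_{>0}\beta$. Both $u'$ and $u''=u^{-1}u'u$ are products of elements of groups $U_\gamma$ with $\gamma\in\mathcal D$. So $\theta(\cdot,u')$ and $\theta(\cdot,u'')$ take values in $\mathcal U(\mathcal D)$ almost everywhere. The relation $u'u=uu''$ gives
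$$\theta(n,u')\,\theta(nu',u)=\theta(n,u)\,\theta(nu,u'').$$
The group $\mathcal U_\alpha$ normalizes $\mathcal U(\mathcal D)$ and meets it trivially. Projecting the semidirect product to $\mathcal U_\alpha$, we get
$$\theta(nu',u)=\theta(n,u)\quad\text{for almost every }n.\tag{3.2}$$

If $\alpha$ is not simple, (3.2) and (F1) show that $\theta(\cdot,u)$ is almost everywhere constant. These groups $U_\alpha$ generate $N^+$, so (i) defines a measurable homomorphism $\rho$. Measurable homomorphisms are continuous.

For $m$ in a simple root group, (3.2) gives $\theta(nw,m)=\theta(n,m)$. Then (ii) follows from the relation $wm=m(m^{-1}wm)$. It extends to all $m$ by (F1) and the cocycle identity. Similarly, (iii) follows from (3.2) and the relation $uu'=u'u\,(u^{-1}u'^{-1}uu')$, whose last factor lies in $N^+$.

For central $z$, (ii) says that $\psi(n)\rho(z)\psi(n)^{-1}$ is invariant under right translation of $n$. Finally, $\psi(zn)=\psi(nz)=\psi(n)\rho(z)=\sigma(z)\psi(n)$. ∎

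## 4. From a thin map to a map of Lie algebras

Let $H=H_1\times\dots\times H_m$ be as in Theorem B. Let $\mathfrak h$ be the sum of the Lie algebras of those $H_i$ for which $\ell_i$ is a finite extension of $k$, regarded as a Lie algebra over $k$.

**Theorem 4.1.** *Let $G$ be as in §2, and suppose there is a thin map $f:G\to H$. Then there are a Lie algebra grading $\mathfrak h=\bigoplus_{\chi\in\mathfrak a^*}\mathfrak h_\chi$ and an injective $k$-linear map $\iota:\mathfrak n\to\mathfrak h$ such that $\iota(\mathfrak g_\gamma)\subset\mathfrak h_\gamma$ and*
$$\iota[x,y]=[\iota x,\iota y]\qquad(x\in\mathfrak g_\beta,\ y\in\mathfrak g_\gamma)\tag{$*$}$$
*for all positive roots $\beta,\gamma$ that are not multiples of the same simple root.*

*Proof.* **Step 1: a stationary map.** We construct an ergodic probability-preserving right action of $S$ on a space $\Omega$, and a Borel family of uniformly thin maps $f_\omega:S\to H$, such that
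$$f_\omega(ss')=f_\omega(s)f_{\omega s}(s').$$

Restrict $f$ to a separated net in $S$, and view its graph as a closed subset of $S\times H$. Take the closure of its left $(S\times H)$-orbit in the Chabauty topology, and remove the empty set. Each element of the resulting space is the graph of a map on a separated net. These maps are uniformly thin, since every finite part of such a graph is a limit of translates of finite parts of the original graph.

The group $H$ acts freely, properly and cocompactly on this space. Let $\Omega$ be the compact metrizable quotient, with $\omega s=s^{-1}\omega$. Since $S$ is amenable, $\Omega$ carries an ergodic invariant probability measure.

Choose, in a Borel way, a point of the net of $\omega$ in a fixed compact subset of $S$. Let $\hat\omega$ be the representative of $\omega$ that takes the value $1$ there. Define $f_\omega(s)$ by $s^{-1}\hat\omega=f_\omega(s)\,\widehat{\omega s}$. This is a cocycle, and $f_\omega(s)$ is the value of $\hat\omega$ at a net point boundedly close to $s$.

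**Step 2: Lyapunov gradings.** We use the representation $V=\mathfrak h$ of $H$, together with one faithful algebraic representation $V$ of each factor $H_i$ that does not contribute to $\mathfrak h$. By the Cartan decomposition, the word length of $h\in H$ is comparable, up to an additive constant, to the maximum of $\log\|h^{\pm1}\|$ over these representations.

Fix one such $V$. For almost every $\omega$ there is a unique grading $V_\chi(\omega)$ such that for each $v\in\Lambda$, as $t\to+\infty$,
$$\|f_\omega(a_{tv})^{-1}x\|=q^{o(t)}\max_\chi q^{-t\chi(v)}\|x_\chi\|\quad\text{uniformly in }x.\tag{4.1}$$
For a single $v$, this is the multiplicative ergodic theorem for bounded invertible cocycles over a local field ([Ra], [Ma, Ch. V]). The splitting for one $v$ is equivariant under all of $\Lambda$, so these splittings have a common refinement. On each piece of the refinement, each $v$ has a single exponent. This exponent is $\Lambda$-invariant and is computed from the determinant, so it is additive in $v$ by Birkhoff's theorem. This gives (4.1).

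Call such $\omega$ *regular*. When $\omega n$ is regular, put $V_\chi(\omega,n)=f_\omega(n)V_\chi(\omega n)$. Then
$$\operatorname{ord}_n(x,v)=-\lim_{t\to\infty}t^{-1}\log_q\|f_\omega(na_{tv})^{-1}x\|.$$
Since $f_\omega$ is coarsely Lipschitz, the coherence identity holds. In particular the weights and their multiplicities are $S$-invariant, hence almost surely constant.

For almost every $\omega$ we therefore have a coherent family. We take $V_\chi(\omega)$ as its reference grading, and obtain $\psi_\omega,\theta_\omega,\rho_\omega$ from §3.

Uniqueness of $\psi$ gives $\psi_{\omega n}(m)=J\theta_\omega(n,m)J^{-1}$, where $J=f_\omega(n)^{-1}\psi_\omega(n)$. Hence $\rho_{\omega n}=J\rho_\omega J^{-1}$. By invariance of the measure it also follows that, for each $w\in N^+$,
$$\psi_\omega(w)=\rho_\omega(w)\quad\text{for almost every }\omega.\tag{4.2}$$
For $a=a_v$ we have $V_\chi(\omega a,n)=f_\omega(a)^{-1}V_\chi(\omega,ana^{-1})$. Therefore
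$$\rho_{\omega a}(w)=f_\omega(a)^{-1}\rho_\omega(awa^{-1})f_\omega(a).\tag{4.3}$$

**Step 3: the homomorphism $\rho_\omega$.** Suppose first that $V$ is defined over a field $\ell$ that is not a finite extension of $k$. Then $\rho_\omega$ is trivial. In positive characteristic, this is because $N^+$ is divisible and $\mathcal U(\mathcal C^+)$ has finite exponent. In characteristic zero, $s\mapsto\log\rho_\omega(\exp sx)$ is continuous and $\mathbb Q$-linear. It vanishes because some sequence of rationals tends to $0$ in $k$ but not in $\ell$.

Now let $V=\mathfrak h$. If $x\in V_\chi(\omega)$ and $y\in V_{\chi'}(\omega)$ have nonzero bracket, then (4.1) gives $\operatorname{ord}([x,y],v)\ge(\chi+\chi')(v)$ for all $v\in\Lambda$. So $[x,y]\in V_{\chi+\chi'}(\omega)$, and the gradings respect the bracket. Thus $\rho_\omega$ takes values in unipotent automorphisms. It has a differential $d\rho_\omega:\mathfrak n^+\to\operatorname{Der}\mathfrak h=\mathfrak h$.

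For $x\in\mathfrak g_\gamma\subset\mathfrak n^+$, equation (4.3) becomes
$$d\rho_{\omega a_{tv}}(x)=\varpi^{t\gamma(v)}f_\omega(a_{tv})^{-1}d\rho_\omega(x).$$
By Poincaré recurrence, the left side is almost surely bounded along a sequence $t\to\infty$. By (4.1), each weight $\chi$ occurring in $d\rho_\omega(x)$ then satisfies $\chi(v)\ge\gamma(v)$ for all $v\in\Lambda$. Hence $d\rho_\omega(\mathfrak g_\gamma)\subset V_\gamma(\omega)$.

**Step 4: injectivity on each highest root space.** By Step 2, the subspace $\ker d\rho_\omega\cap\mathfrak g_\delta$ is an $S$-invariant function of $\omega$. So it is almost surely constant. Suppose it contains $x\ne0$, and put $z_s=\exp(sx)$ for $s\in k$, $|s|\le1$.

By (4.2) and Step 3, we can fix $\omega$ so that, for almost every $s$, we have $V_\chi(\omega,z_s)=V_\chi(\omega)$ in every one of our representations. Choose $v\in\Lambda$ with $\delta(v)>0$, and put $b_t=a_{-tv}$. By (4.1), the norms $\|f_\omega(b_t)^{-1}\cdot\|$ and $\|f_\omega(z_sb_t)^{-1}\cdot\|$ agree up to a factor $q^{o(t)}$. Therefore
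$$d\big(f_\omega(b_t),f_\omega(z_sb_t)\big)=o(t)\quad\text{for almost every }s.$$

Given $\varepsilon>0$, for large $t$ this distance is at most $\varepsilon t$ for at least half of the parameters $s$. The corresponding points
$$z_sb_t=b_t\exp(\varpi^{t\delta(v)}sx)$$
lie in a ball of radius $Ct$. A unit ball accounts for a set of parameters of measure at most $Cq^{-t\delta(v)}$. So at least $cq^{t\delta(v)}$ unit balls are needed to cover these points. For small $\varepsilon$ this contradicts (2.1).

**Step 5: the simple roots.** Fix a typical $\omega$, put $\mathfrak h_\chi=V_\chi(\omega)$, and drop $\omega$ from the notation. The graph $\mathfrak r$ of $d\rho$ is a graded subalgebra of the graded nilpotent Lie algebra $\mathfrak n\oplus\bigoplus_{\chi\in\mathcal C^+}\mathfrak h_\chi$.

For each simple $\alpha$, choose bases of $\mathfrak g_\alpha$ and $\mathfrak g_{2\alpha}$. Choose one $n$ at which (ii) and (iii) of Lemma 3.1 hold for the exponentials of all these basis vectors and for a countable dense set of $w$. For a basis vector $x$ belonging to $\alpha$, write
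$$\theta(n,\exp x)=\exp\operatorname{ad}y(x),\qquad y(x)\in\bigoplus_{t>0}\mathfrak h_{t\alpha},$$
and put $\hat x=(x,y(x))$.

By (ii), $\exp\hat x$ normalizes $\exp\mathfrak r$, so $[\hat x,\mathfrak r]\subset\mathfrak r$. If $x,x'$ belong to different simple roots, then (iii) says that $\exp\hat x$ and $\exp\hat x'$ commute modulo $\exp\mathfrak r$. So $[\hat x,\hat x']\in\mathfrak r$.

Define $\iota=d\rho$ on $\mathfrak n^+$. For a basis vector $x\in\mathfrak g_\gamma$, let $\iota(x)$ be the $\gamma$-component of $y(x)$, and extend linearly. Taking homogeneous components in the two inclusions above gives $(*)$, because distinct simple roots are linearly independent.

The kernel of $\iota$ is graded. If it is nonzero, choose $0\ne x\in\mathfrak g_\gamma\cap\ker\iota$ with $\gamma$ of maximal height. By Step 4, $\gamma$ is not a highest root. There is then a root vector $y$ with $[x,y]\ne0$ to which $(*)$ applies. If $\gamma$ is a multiple of a simple root, this follows from (F3) applied to an adjacent simple root; otherwise it follows from (F2). Then $[x,y]\in\ker\iota$ has greater height, a contradiction. ∎

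**Proof of Theorem B.** The grading of Theorem 4.1 comes from a $k$-split torus of automorphisms of $\mathfrak h$. This torus preserves each simple ideal. Compose $\iota$ with the projection to a simple ideal $\mathfrak h_i$, chosen so that the resulting map $\iota_i$ is nonzero on $\mathfrak g_\delta$.

Suppose $\iota_i$ vanishes on $\mathfrak g_\alpha\oplus\mathfrak g_{2\alpha}$ for some simple $\alpha$. By (F1), $(*)$ and induction on height, it then vanishes on every $\mathfrak g_\gamma$ with $\gamma$ involving $\alpha$. This includes $\mathfrak g_\delta$, a contradiction. So the weights of $\mathfrak h_i$ span $\mathfrak a^*$, and $H_i$ has rank at least $r$. ∎

## 5. Equal rank: proof of Theorem C

In this section $G$ and $H$ are the identity components of the isometry groups of $X$ and $Y$, and $f:X\to Y$ is Borel and thin. The maps $f\circ s$, for $s\in G$, are thin with the same constants. Fix a bounded nonempty open set $B\subset G$.

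### 5.1. Random pairs are undistorted

**Lemma 5.1.** *There are $c,C>0$, depending only on $X$, $Y$, $B$ and the constants of $f$, such that for all $p,p'\in X$,*
$$\operatorname{Haar}\{g\in B:\ d(f(gp),f(gp'))\le c\,d(p,p')\}\le Ce^{-c\,d(p,p')}.$$

*Proof.* Put $D=d(p,p')$. Starting from a norm on $\mathfrak g$ invariant under the stabilizer $K$ of $o$, define $\|\xi\|_{go}=\|\mathrm{Ad}(g)^{-1}\xi\|$. We first show that, after possibly exchanging $p$ and $p'$, there is $\xi\in\mathfrak g$ with
$$\|\xi\|_o\le1,\qquad\|\xi\|_p\le1,\qquad\|\xi\|_{p'}\ge c_1e^{c_1D}.$$

Using $K$, we may assume $p=e^uo$ and $p'=e^vno$, with $u,v\in\mathfrak a$ and $n\in N$. Fix a small $\eta>0$. If $d(o,no)\ge\eta D$, then a fixed regular unit vector $\xi\in\mathfrak a$ works, by (F4).

Otherwise $|u-v|\ge D/2$. Write $t_+=\max(t,0)$. Since $t=t_+-(-t)_+$, some root $\gamma$ satisfies $|\gamma(u)_+-\gamma(v)_+|\ge cD$, with $c$ independent of $\eta$. For a unit vector $\xi\in\mathfrak g_{-\gamma}$,
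$$\max(\|\xi\|_o,\|\xi\|_p)=e^{\gamma(u)_+},\qquad\max(\|\xi\|_o,\|\xi\|_{p'})=e^{\gamma(v)_++O(\eta D)}.$$
For small $\eta$, a multiple of $\xi$ works.

In both cases $\operatorname{ad}\xi$ has bounded real spectrum. Interpolating the logarithm shows that, for $|t|\le1$, the operator $t\operatorname{ad}\xi$ is a polynomial in $\mathrm{Ad}\exp(t\xi)$ of bounded degree and with bounded coefficients. Hence
$$d(\exp(t\xi)p',p')\le2\quad\Longrightarrow\quad|t|\le C/\|\xi\|_{p'}\le Ce^{-c_1D}.\tag{5.1}$$

Call $g$ *bad* if $d(f(gp),f(gp'))\le\varepsilon D$. Fix any $g$, and let $t\in[0,1]$. If $g\exp(t\xi)$ is bad, then
$$g\exp(t\xi)p'\in B(gp,D+C)\cap f^{-1}B(f(gp),\varepsilon D+C).$$
By (2.1) and (5.1), these $t$ have measure at most $C_\varepsilon e^{C\varepsilon D-c_1D}$. Choose $\varepsilon$ small. Integrating over $g$ in a fixed bounded neighbourhood of $B$, and using right invariance of Haar measure, proves the lemma. ∎

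For $\alpha\in\Psi$ fix $0\ne x_\alpha\in\mathfrak g_\alpha$. For $j\in\mathbb Z$, consider the flat $\{e^vo:v\in\mathfrak a\}$ together with the half-flat
$$\{\exp(e^jx_\alpha)e^vo:\ \alpha(v)\le j\}.$$
Both lie in a totally geodesic $\mathbb H^2\times\mathbb R^{r-1}$. Up to a uniform additive error, their union is $\mathfrak a$ with an extra half-space attached along $\{\alpha=j\}$. This is the product of a tripod and $\mathbb R^{r-1}$.

Let $Z_R$ be the set of all these points with $\alpha\in\Psi$, $v\in\Lambda$, $|v|\le R$ and $|j|\le R$. Its size is polynomial in $R$. Call $g\in G$ **$M$-good** if, for every integer $R\ge M$,
$$d(f(gp),f(gp'))>c\,d(p,p')\quad\text{for all }p,p'\in Z_R\text{ with }d(p,p')\ge\sqrt R .$$
Lemma 5.1 gives
$$\sup_{s\in G}\operatorname{Haar}\{g\in B: sg\text{ is not }M\text{-good}\}\le\sum_{R\ge M}CR^Ce^{-c\sqrt R}\xrightarrow[M\to\infty]{}0.\tag{5.2}$$
In particular, almost every $g$ is *good*, meaning $M$-good for some $M$. Put $\varphi_g(v)=f(ge^vo)$.

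### 5.2. Good flats follow flats

We use the following results of Kleiner and Leeb [KL, §§4.4, 4.6, Theorem 5.2.1, Corollary 7.2.4].

- An asymptotic cone of $Y$ is an $r$-dimensional Euclidean building, and its $r$-flats are its apartments.
- Two apartments meet in a finite intersection of half-apartments.
- A bi-Lipschitz image of $\mathbb R^r$ lies in finitely many apartments.

We also use Fisher and Whyte's higher rank Mostow–Morse lemma [FW, §3.1]. It says that outside finitely many flats of codimension 2, a bi-Lipschitz image of $\mathbb R^r$ is locally contained in one apartment. The next proof follows their argument.

**Lemma 5.2.** *Let the elements $g_n$ be $M$-good and let $R_n\to\infty$. Let $Y_\infty$ be an ultralimit of $(Y,d/R_n,f(g_no))$. The ultralimit $\varphi:\mathfrak a\to Y_\infty$ of the maps $v\mapsto\varphi_{g_n}(R_nv)$ is a similarity onto an apartment. It takes walls to walls, and its ratio lies in a fixed interval $[c,C]$.*

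*Proof.* Let $\alpha\in\Psi$ and $b\in\mathbb R$, and use the half-flats with $j=\lfloor bR_n\rfloor$. Goodness shows that $\varphi$ extends to a bi-Lipschitz embedding of $(\text{tripod})\times\mathbb R^{r-1}$, branching along $\{\alpha=b\}$. The constants are uniform.

Outside a closed set $\Sigma\subset\mathfrak a$ of Hausdorff dimension at most $r-2$, the map $\varphi$ locally takes values in one apartment. Let $x\notin\Sigma$ be a point of differentiability, and let $A_1$ be such an apartment at $x$.

Take $b=\alpha(x)$. The image of the extension lies in finitely many apartments $A_1,\dots,A_m$. The frontiers in $A_1$ of the sets $A_1\cap A_i$ lie in finitely many walls. Away from these walls, $A_1$ is open in $\bigcup A_i$. No neighbourhood of a branch point embeds in $\mathbb R^r$, by invariance of domain. So near $x$, the hyperplane $\{\alpha=b\}$ maps into these walls. Hence $D\varphi(x)$ takes $\ker\alpha$ to a root hyperplane.

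This holds for every $\alpha$. By (W), $D\varphi(x)=\lambda(x)O(x)$, where $\lambda(x)>0$ and $O(x)$ lies in the finite set of linear isometries taking root hyperplanes to root hyperplanes. Thus $\varphi$ is locally 1-quasiconformal off $\Sigma$, hence smooth there [Ge, Re]. So $O$ is locally constant, and then so is $\lambda$, because $r\ge2$. As $\mathfrak a\setminus\Sigma$ is connected, $\lambda$ is constant.

Almost every segment from a point outside $\Sigma$ misses $\Sigma$. Its image is a local geodesic in a CAT(0) space, hence a geodesic. So $\varphi$ multiplies all distances by $\lambda$. ∎

**Lemma 5.3.** *If $g$ is $M$-good, there is a maximal flat $F(g)\subset Y$ with $d(f(go),F(g))\le C(M)$. There is also a linear isometry $O_g$ from $\mathfrak a$ to the directions of $F(g)$, taking root hyperplanes to root hyperplanes, such that for every $v\ne0$ the path $\varphi_g(tv)$ converges to the point $b_g(v)\in\partial F(g)$ in direction $O_gv$.*

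*Proof.* We claim that for each small $\varepsilon>0$ there are $R_0,\eta>0$, depending on $\varepsilon$ and $M$, with the following property:

> If $g$ is $M$-good, $F$ is a maximal flat, and $d(\varphi_g(v),F)\le\eta R$ for $|v|\le R$, then $d(\varphi_g(v),F)\le\varepsilon|v|$ for $R_0\le|v|\le R$.

Otherwise, take counterexamples $g_n,F_n,R_n$ with $\eta=1/n$ and $R_0=n$. Choose a violating vector $v_n$ whose norm exceeds half the supremum of the norms of violating vectors. Then $|v_n|\to\infty$. Also $R_n/|v_n|\to\infty$, because $\varepsilon|v_n|<R_n/n$.

Rescale by $|v_n|$ and apply Lemma 5.2. We get apartments $\varphi(\mathfrak a)$ and $F_\infty$ with $d(\varphi(v),F_\infty)\le\varepsilon|v|$ for $|v|\ge2$. So the centre of each chamber at infinity of $\varphi(\mathfrak a)$ is at Tits distance $O(\varepsilon)$ from $\partial F_\infty$. For small $\varepsilon$, that chamber must lie in $\partial F_\infty$. The two apartments therefore have the same boundary, and coincide. This contradicts $d(\varphi(v),F_\infty)\ge\varepsilon$ at $v=\lim v_n/|v_n|$, and proves the claim.

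Now fix $g$. Any two points of $Y_\infty$ lie in an ultralimit of maximal flats. Choosing two distant points on a regular line shows that every bounded subset of an apartment lies in such an ultralimit. So Lemma 5.2 provides $R_n\to\infty$ and maximal flats $F_n$ with
$$\sup_{|v|\le R_n}d(\varphi_g(v),F_n)=o(R_n).$$
By the claim, the $F_n$ eventually meet $B(f(go),C(M))$. A subsequence converges to a flat $F(g)$. Applying the claim for every $\varepsilon$ gives $d(\varphi_g(v),F(g))=o(|v|)$.

Let $\bar\varphi$ be the projection of $\varphi_g$ to $F(g)$, and take $\bar\varphi(0)$ as origin. By Lemma 5.2, every limit of $\bar\varphi(R\,\cdot)/R$ as $R\to\infty$ has the form $\lambda O$, with $\lambda\in[c,C]$ and $O$ in a finite set. The rescalings at $R$ and $R+1$ differ by $o(1)$ on the unit ball. So $O$ is the same for all limits, and we call it $O_g$. The convergence of $\varphi_g(tv)$ follows. ∎

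### 5.3. Equivariance

For good $g$, let $T_g(v)\in\mathfrak h$ be the infinitesimal transvection along $F(g)$ with velocity $O_gv$. Let $V_\chi(g)$ be the joint eigenspaces of $\operatorname{ad}T_g$ on $\mathfrak h$. These data are determined by the limits $b_g$, so they are measurable in $g$. Their weights lie in a fixed finite set.

Each point of $Y$ defines a norm on $\mathfrak h$. The number $-\operatorname{ord}_g(x,v)$ is the exponential growth rate of the norm of $x$ along any ray of speed $|v|$ towards $b_g(v)$. Rays at bounded distance in $X$ have images with the same limit. Hence, for almost every $g_0$, the family $n\mapsto V_\chi(g_0n)$ is coherent.

Fix such a $g_0$ and $z\in\exp\mathfrak z$, and put $s=g_0zg_0^{-1}$. Lemma 3.1 gives a unipotent automorphism $\sigma$ of $\mathfrak h$, hence an element of $H$, with $T_{sg_0n}=\sigma T_{g_0n}$. So $b_{sg_0n}=\sigma b_{g_0n}$ for almost every $n$.

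For $v$ in the closed negative chamber, $b_g(v)$ is unchanged when $g$ is multiplied on the right by an element of the opposite minimal parabolic $P^-$. Since $g_0NP^-$ is conull, we have $b_{sg}(v)=\sigma b_g(v)$ for almost every $g$ and all such $v$. For $w\in N_K(\mathfrak a)$ we have $b_{gw}(v)=b_g(\mathrm{Ad}(w)v)$, so the same identity holds for all $v$. Therefore $(s,\sigma)$ belongs to the group
$$L=\{(s,\sigma)\in G\times H:\ F(sg)=\sigma F(g)\text{ for almost every }g\}.$$

The group $L$ is closed, because translation is continuous for local convergence in measure. Its projection to $G$ contains $\exp(\mathrm{Ad}(g_0)\mathfrak z)$ for almost every $g_0$. These subalgebras span the simple Lie algebra $\mathfrak g$, so the projection is onto. By Levi's theorem, the surjection $\operatorname{Lie}L\to\mathfrak g$ splits.

Replace $G$ by its universal cover and $B$ by a lift, shrinking $B$ if necessary. We obtain a continuous homomorphism $\tau:G\to H$ with $F(sg)=\tau(s)F(g)$ for every $s$ and almost every $g$. So there is a flat $F_0$ with $F(g)=\tau(g)F_0$ almost everywhere.

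By (5.2) and Lemma 5.3, there is a constant $C_1$ such that for **every** $s\in G$,
$$\tau(s)^{-1}f(so)\in Q:=\{y\in Y:\ d(y,\tau(g)F_0)\le C_1\text{ for at least half of the }g\in B\}.\tag{5.3}$$
If $\tau$ were trivial, $f(X)$ would lie near a single flat. This contradicts thinness, since $X$ has exponential growth. So $d\tau$ is injective.

We claim that $Q$ is bounded. Otherwise $Q$ accumulates at some $\xi\in\partial Y$. Then $\tau(g)^{-1}\xi\in\partial F_0$ for a set of $g$ of positive measure. The orbit $H\xi$ meets $\partial F_0$ in a finite set. So the stabilizer of $\xi$ in $G$ has positive measure, and equals $G$. Then $\mathfrak g$ embeds in a proper parabolic subalgebra of $\mathfrak h$, and hence in its semisimple quotient. That quotient has real rank less than $r$, a contradiction.

By the Karpelevich–Mostow theorem [Mo], there is $y_0\in Y$ such that $so\mapsto\tau(s)y_0$ is a totally geodesic embedding. It is homothetic because $X$ is irreducible. By (5.3), it is at bounded distance from $f$. ∎

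## 6. Proof of Theorem A

The implications (3)⇒(2)⇒(1) are immediate.

**(4)⇒(3).** This is the $AN$-map construction of [FW]; we check it in arbitrary rank. Integrate the embedding to $\phi:AN\to\operatorname{Aut}(\mathfrak h)^\circ$, and identify $X$ with $AN$. An orbit map $s\mapsto\phi(s)y_0$ is equivariant and Lipschitz.

Put $t=d(y_0,\phi(s)y_0)$. Restricting $\phi(s)^{\pm1}$ to the subalgebra shows that $\mathrm{Ad}(s^{\pm1})$ has norm at most $Ce^{Ct}$ on $\mathfrak a\oplus\mathfrak n$. Write $s=ne^v$. The eigenvalues give $|v|\le Ct+C$. Then (F4) gives $d(o,no)\le Ct+C$. So $d(o,so)\le Ct+C$, as required.

**(1)⇒(4).** Apply Theorem 4.1. Derivations of $\mathfrak h$ are inner, so there is a linear map $T:\mathfrak a\to\mathfrak h_0$ such that $\operatorname{ad}T(v)$ acts on $\mathfrak h_\chi$ by $\chi(v)$. It is injective because every positive root is a weight. If $\iota$ is a homomorphism, then $T\oplus\iota$ is the required embedding. Its image lies in an Iwasawa subalgebra of $\mathfrak h$, so it gives an $AN$-map. It remains to handle the brackets excluded from $(*)$.

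*Case (a).* The root system is reduced and the root spaces are lines. So the excluded brackets vanish on both sides.

*Case (b).* The $\mathfrak h_\chi$ are complex subspaces. Write $\iota=\iota'+\iota''$ as the sum of its complex linear and antilinear parts. Apply $(*)$ to $sx$ and $ty$, for $s,t\in\mathbb C$, and compare coefficients. This shows that $\iota'$ and $\iota''$ each satisfy $(*)$, and that $[\iota'x,\iota''y]=0$ for the same pairs of roots.

On each simple factor of $\mathfrak g$, keep one of $\iota',\iota''$ that is nonzero on $\mathfrak g_\delta$. The root spaces are complex lines, so the excluded brackets now vanish. We obtain a graded homomorphism that is injective on the centre of $\mathfrak n$, hence injective.

*Case (c).* By Theorem B, $Y$ is irreducible. Since the ranks agree, $T(\mathfrak a)$ is a Cartan subspace. The nonzero weights thus form the root system $\Phi'$ of $Y$, which contains the root system $\Phi$ of $X$ as a subset. If $2\alpha\notin\Phi'$ for every $\alpha\in\Phi$, the excluded brackets vanish.

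Otherwise $\Phi'=BC_r=\{\pm e_i\pm e_j,\pm e_i,\pm2e_i\}$, and $\Phi$ contains some $e_i$. Counting root hyperplanes excludes $\Phi=F_4$ and $\Phi=G_2$. If $\Phi$ has type $B$, $C$ or $BC$, then (W) holds, and §5 gives an embedding $\mathfrak g\to\mathfrak h$.

There remains the case where $\Phi$ is simply laced of rank at least 3, and we show that it cannot occur. Call the roots $\pm e_i$ odd and the others even; this parity is additive. Some subsystem $A_3=\{x_i-x_j\}$ of $\Phi$ contains an odd root. Parity splits its four indices into two classes, and the odd roots are those joining the two classes.

A split $2+2$ would put four independent vectors $e_i$ in a 3-dimensional space. So one class is a single index, say $0$. Of the three positive odd roots $\pm(x_i-x_0)$, two carry the same sign. This gives positive roots $\beta,\gamma\in\Phi$ with $\gamma$ and $\beta+\gamma$ both odd. In $\Phi'$ we then have $\langle\beta,\gamma^\vee\rangle=-2$.

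Take nonzero $x\in\mathfrak g_\beta$ and $y\in\mathfrak g_\gamma$. Since $\beta+2\gamma\notin\Phi$, the relation $(*)$ gives $(\operatorname{ad}\iota y)^2\iota x=0$. This contradicts (F3) in $\mathfrak h$. ∎

## 7. Proof of Theorem D

Return to the notation of §2, with $G$ simple. The solvable group $P=\mathbf T(k)N$, viewed as a discrete group, has a right-invariant mean $\mathsf m$. For a coarsely Lipschitz map $\phi$ defined on $G$, and $s\in P$, put
$$L_\phi(s)=\mathsf m\big(g\mapsto d(\phi(g),\phi(gs))\big).$$
This function is subadditive and bounded on compact sets. Fix $z=\exp x$ with $0\ne x\in\mathfrak g_\delta$, and fix $v_0\in\Lambda$ with $\delta(v_0)>0$. Put $z_t=a_{tv_0}za_{-tv_0}$.

**Lemma 7.1.** *If the target of $\phi$ is Gromov hyperbolic, then $L_\phi(z_t)=o(t)$.*

*Proof.* Write $z=u_1\cdots u_j$ with each $u_i$ in a simple root group. Let $\Gamma$ be the countable group generated by the $u_i$ and the $a_v$. For $g\in P$, consider the pseudometric $(s,s')\mapsto d(\phi(gs),\phi(gs'))$ on $\Gamma$. These lie in a compact metrizable space of uniformly hyperbolic pseudometrics bounded by $Cd_G+C$. Pushing $\mathsf m$ forward gives a random pseudometric $d$ whose law is $\Gamma$-invariant, with $\mathbb E\,d(s,s')=L_\phi(s^{-1}s')$.

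By Kingman's theorem, the limits $\lambda_n(v)=\lim_t d(n,na_{tv})/t$ exist almost surely and in $L^1$, for all $n\in\Gamma\cap N$ and $v\in\Lambda$. They are unchanged if the ray is replaced by a parallel ray $na_{v'+tv}$. Stationarity and $L^1$ convergence then show that $\lambda_n$ is symmetric and subadditive. So it extends to a seminorm on $\mathfrak a$.

If $u\in\Gamma\cap U_\alpha$ and $\alpha(v)\ge0$, the rays $na_{tv}$ and $nua_{tv}$ stay at bounded distance. One of $\pm v$ satisfies this inequality, so $\lambda_{nu}=\lambda_n$. Since $\Gamma\cap N$ is generated by root elements, $\lambda=\lambda_n$ does not depend on $n$.

Consider sequences $(x_t)$ with bounded steps and positive speed $l=\lim d(1,x_t)/t$. Write $(\cdot|\cdot)$ for the Gromov product at $1$. Call two such sequences equivalent if $\liminf(x_t|y_t)/t>0$. By hyperbolicity, this is an equivalence relation.

For small $\varepsilon$, the standard chain inequality gives
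$$e^{-\varepsilon(x_t|x_s)}\le C\sum_{i\ge t}e^{-\varepsilon(x_i|x_{i+1})}\qquad(s>t).$$
Hence $(x_t|x_s)\ge lt-o(t)$, uniformly in $s\ge t$. Suppose $(x_t)$ and $(y_t)$ are equivalent and have the same speed. Apply hyperbolicity to $x_t,x_s,y_s,y_t$ and let $s\to\infty$. This gives $(x_t|y_t)\ge lt-o(t)$, so
$$d(x_t,y_t)=o(t).\tag{7.1}$$

When $\lambda(v)>0$, let $[n,v]$ be the class of the sequence $(na_{tv})$. It is unchanged when $v$ is multiplied by a positive integer, so it is defined for rational $v$. The Lipschitz bound gives $[n,v']=[n,v]$ whenever $|v-v'|<c\lambda(v)$. So $[n,v]$ depends only on $n$ and on the connected component of $\mathfrak a\setminus\ker\lambda$ containing $v$.

Such a component is either dense in $\mathfrak a$ or an open half-space. It therefore meets $\{\alpha>0\}$ for all $\alpha\in\Psi$ with at most one exception. For every non-exceptional $\alpha$ and every $u\in\Gamma\cap U_\alpha$, we get $[nu,v]=[n,v]$.

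Now $z$ lies in a non-simple root group, and is also a product of elements of simple root groups. One of these two descriptions avoids the exceptional root. Hence $[z,v]=[1,v]$ whenever $\lambda(v)>0$.

If $\lambda(v_0)>0$, then (7.1) gives $d(a_{-tv_0},za_{-tv_0})=o(t)$. If $\lambda(v_0)=0$, the same follows from the triangle inequality. Taking expectations, by dominated convergence, proves the lemma. ∎

Suppose $f:G\to M$ is thin. Applying Lemma 7.1 to each hyperbolic factor gives $L_f(z_t)=o(t)$. By subadditivity, the same estimate holds uniformly for the elements
$$bz_tb^{-1}=\exp\big(\delta(b)\varpi^{t\delta(v_0)}x\big),$$
where $b$ ranges over a compact neighbourhood of $1$ in $\mathbf T(k)$.

These elements have length $O(t)$, and the values $\delta(b)$ contain an open subset of $k$. So among them is a set $W_t$ of at least $cq^{t\delta(v_0)}$ points at pairwise distance greater than 2. Since $\mathsf m$ is linear and positive, there is $g_t\in P$ with
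$$\frac1{|W_t|}\sum_{w\in W_t}d\big(f(g_t),f(g_tw)\big)=o(t).$$
At least half of $g_tW_t$ then maps into a ball of radius $o(t)$. This contradicts (2.1). ∎
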